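\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fC}{\mathfrak{C}}
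\newcommand{\fX}{\mathfrak{X}}
\newcommand{\sO}{\mathscr{O}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\begin{document}
\title{Minimal log discrepancies on bounded varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the ACC for minimal log discrepancies on a fixed normal variety of any dimension, and more generally on a bounded set of normal varieties. The singularities are arbitrary and the boundaries need not be bounded. In the same generality we prove the ACC for $a$-lc thresholds, the uniform $\fm$-adic semi-continuity and the boundedness conjecture of Musta\c{t}\u{a} and Nakamura.
\end{abstract}

\maketitle

\section{Introduction}
Shokurov conjectured that in each dimension the minimal log discrepancies satisfy the ascending chain condition (ACC), provided that the coefficients of the boundaries satisfy the descending chain condition (DCC). He showed that this conjecture and the lower semi-continuity of minimal log discrepancies would give the termination of flips \cite{Sh04}. Landi \cite{La} has recently posted a proof of the lower semi-continuity. The ACC remains open.

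Much of the work on the ACC concerns the case when the variety is fixed and only the boundary moves. Building on the work of Musta\c{t}\u{a} and Nakamura \cite{MN18}, Kawakita \cite{K21} showed that on a fixed klt germ the ACC is equivalent to three other conjectures. He went on to prove all four on smooth threefolds \cite{Ka} and then on any fixed normal threefold \cite{Kb}. Both proofs rest on the classification of threefold divisorial contractions. In this paper we prove the four conjectures in every dimension, for arbitrary singularities, and uniformly as the variety moves in a bounded family.

We call a set $\fX$ of normal varieties \textit{bounded} if there is a projective morphism $\cX\to S$ of schemes of finite type such that every member of $\fX$ is covered by open sets isomorphic to open subschemes of closed fibres. A single normal variety forms a bounded set. For a triple $(X,\Delta,\fa)$ with a boundary $\Delta$ and an $\bR$-ideal $\fa$, the notation $\Delta,\fa\in I$ means that $I$ contains the coefficients of $\Delta$ and the exponents of $\fa$.

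In the following four theorems, $\fX$ is a bounded set of normal varieties and $I\subset\bR_{>0}$ is a DCC set.

\begin{theorem}[ACC for minimal log discrepancies]\label{thm:main}
The ACC holds for the set
\[
\{\mld_\eta(X,\Delta,\fa)\mid X\in\fX,\ \eta\in X,\ \Delta,\fa\in I\}.
\]
\end{theorem}

\begin{theorem}[ACC for $a$-lc thresholds]\label{thm:alc}
For every real number $a\ge0$, the ACC holds for the set
\[
\biggl\{\tau\ge0\;\biggm|
\begin{array}{l}
X\in\fX,\ \eta\in X,\ \Delta,\fa,\fb\in I,\ \textup{$\fb$ non-trivial at $\eta$},\\
\mld_\eta(X,\Delta,\fa\fb^\tau)=a
\end{array}
\biggr\}.
\]
\end{theorem}

\begin{theorem}[Uniform $\fm$-adic semi-continuity]\label{thm:adic}
There is an integer $l=l(\fX,I)$ with the following property. Let $(X,\Delta)$ be a pair with $X\in\fX$ and $\Delta\in I$, and let $o\in X$ be a closed point with ideal $\fm$. If $\bR$-ideals $\fa=\prod_j\fa_j^{\sigma_j}$ and $\fb=\prod_j\fb_j^{\sigma_j}$ satisfy $\sigma_j\in I$ and $\fa_j+\fm^l=\fb_j+\fm^l$ for all $j$, then $\mld_o(X,\Delta,\fa)=\mld_o(X,\Delta,\fb)$.
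\end{theorem}

\begin{theorem}[Boundedness]\label{thm:bounded}
There is an integer $l=l(\fX,I)$ with the following property. Let $(X,\Delta,\fa)$ be a triple with $X\in\fX$ and $\Delta,\fa\in I$, and let $o\in X$ be a closed point. Then $\mld_o(X,\Delta,\fa)$ is computed by a divisor $E$ such that $a_E(X,\Gamma)\le l$ for every pair $(X,\Gamma)$. In particular, $a_E(X)\le l$ if $K_X$ is $\bQ$-Cartier.
\end{theorem}

The last theorem contains the conjecture of \cite{MN18}, which is the case of one klt germ and a finite set $I$. Earlier results on the ACC in arbitrary dimension include the case of a fixed variety and a finite set $I$ \cite{K14}, the case of lc thresholds on bounded singularities \cite{dFEM11}, the case of pairs whose local volume is bounded away from zero \cite{HLQ}, and the case when the boundary is bounded along with the variety \cite{CL}. We do not prove Shokurov's conjecture for an unbounded set of varieties, so the termination of flips does not follow.

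We explain the proof. After passing to a terminal model, we consider a sequence of divisors $E$ computing minimal log discrepancies such that $a_E(X)$ diverges. We shall replace them by divisors of much smaller log discrepancy. The set of arcs attached to $E$ is thick in some coordinate directions and very thin in the others. We absorb the thick directions into the base field. In the thin directions only a bounded number of Taylor coefficients of the ideals matter. The whole sequence is therefore governed by one morphism of finite type, which we make toroidal. The log discrepancy is then bounded from below by a linear function of the contact orders with the toroidal boundary. By the DCC, we can make all the large contact orders small in such a way that this function does not increase or becomes negative (Section~\ref{sct:substitute}).

This operation changes the ideals, and we return to the original ones by a specialisation (Section~\ref{sct:special}). On a smooth variety, the semi-continuity of the dimension of jet schemes suffices for this purpose, as in \cite{EMY03}. On a singular variety it does not, because a second intersection of the arc with the singular locus runs into the origin. We control this by a variant of Drinfeld's model of the arc space \cite{Dr} (Section~\ref{sct:deform}), and show that the second intersection causes no loss of dimension if its contact orders are sufficiently divisible (Theorem~\ref{thm:mobile}).

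For this last point we use the theorem in a recent preprint of Z.~Xu \cite{Xu} that a klt Fano variety has a free rational curve in its smooth locus. It was also obtained by Chen and Tseng \cite{CT}. The idea of removing exceptional divisors one at a time along an MMP, by attaching rational curves in the contracted fibres, is taken from these two papers. Toroidalisation was applied to points over valued fields by Denef \cite{De16}. We do not use the lower semi-continuity of minimal log discrepancies.

\section{Preliminaries}
The ground field is $k=\bC$. A counterexample to any of the four theorems involves only countably many objects of finite type, so the theorems extend to every algebraically closed field of characteristic zero by the Lefschetz principle. The set $\bN$ contains zero. For singularities of pairs we follow \cite{KM98}.

A \textit{pair} $(X,\Delta)$ is a normal variety with an effective $\bR$-divisor such that $K_X+\Delta$ is $\bR$-Cartier. A \textit{triple} is a pair together with an $\bR$-\textit{ideal}, that is, a finite formal product $\fa=\prod_j\fa_j^{\sigma_j}$ of non-zero ideal sheaves with exponents $\sigma_j>0$. A divisor $E$ over $X$ has centre $c_X(E)$ and log discrepancy $a_E(X,\Delta,\fa)=a_E(X,\Delta)-\sum_j\sigma_j\ord_E\fa_j$. For a non-generic point $\eta\in X$, we write $\mld_\eta(X,\Delta,\fa)$ for the infimum of these numbers over all $E$ with centre $\overline{\{\eta\}}$. It is understood to be $-\infty$ if one of them is negative. Such an $E$ \textit{computes} it if its log discrepancy is the infimum or is negative. A computing divisor always exists. For a general closed point $o$ of $\overline{\{\eta\}}$ one has
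\begin{equation}\label{eqn:closed}
\mld_\eta(X,\Delta,\fa)=\mld_o(X,\Delta,\fa)-\dim\overline{\{\eta\}}.
\end{equation}

\begin{definition}\label{dfn:chart}
A \textit{chart} is an affine variety $X$ of dimension $n$ with canonical singularities, endowed with
\begin{itemize}
\item
a positive integer $r$ and a generator $\omega$ of $\sO_X(rK_X)$,
\item
a finite surjective morphism $x=(x_1,\ldots,x_n)\colon X\to\bA^n$, and
\item
generators $1,y_1,\ldots,y_\mu$ of the $k[x]$-module $\sO(X)$ such that $y=y_1$ generates the field $k(X)$ over $k(x)$.
\end{itemize}
We write $G\in k[x][Y]$ for the minimal polynomial of $y$ and define $\delta,R\in\sO(X)$ by
\[
\delta=\frac{\partial G}{\partial Y}(x,y),\qquad(dx_1\wedge\cdots\wedge dx_n)^{\otimes r}=R\omega.
\]
A set of charts is \textit{bounded} if one constant bounds $n$, $r$, $\mu$, the degrees of generators of the ideal of $X\subset\bA^{n+\mu}$, the degrees of polynomials representing $\delta$ and $R$, and the ratios $\ord_ER/a_E(X)$ for all divisors $E$ over $X$.
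\end{definition}

Until the end of Section~\ref{sct:special}, $X$ is a chart. It is the normalisation of the hypersurface $G=0$, and where $\delta\neq0$ it coincides with the hypersurface and is \'etale over $\bA^n$. The classical relation between the conductor and the different \cite[III.6]{Se79} shows that $\delta\sO(X)\subset k[x,y]$ and that $R$ divides $\delta^r$.

An \textit{arc} of $X$ over an algebraically closed field $F\supset k$ is a $k$-morphism $\gamma\colon\Spec F[[t]]\to X$. We always require that $\delta(\gamma)\neq0$. Thus an arc is the same as a solution of $G=0$ in $F[[t]]$ with $\delta\neq0$. We set $\ord_\gamma f=\ord_tf(\gamma)$ and $\rho(\gamma)=r^{-1}\ord_\gamma R$. For a field $k\subset L\subset F$, we define
\[
\codim_L\gamma=\sup_M\bigl(nM-\trdeg_LL(x(\gamma)\bmod t^M)\bigr),\qquad a_L(\gamma)=\codim_L\gamma-\rho(\gamma),
\]
where $L(x(\gamma)\bmod t^M)$ is generated by the $nM$ coefficients of degree less than $M$. A derivation of $F$ acts on $F[[t]]$ coefficientwise and never lowers the order. Recall that the transcendence degree over $L$ of $c_1,\ldots,c_h\in F$ is the dimension of the space $\{(\partial c_1,\ldots,\partial c_h)\mid\partial\in\Der_LF\}$.

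\begin{lemma}\label{lem:arc}
\begin{enumerate}
\item\label{itm:arc-div}
If $\codim_k\gamma$ is finite and $\gamma(0)$ is not the generic point of $X$, then $\ord_\gamma=b\ord_E$ for a positive integer $b$ and a divisor $E$ over $X$ such that $ba_E(X)\le a_k(\gamma)$. In particular $a_k(\gamma)\ge1$.
\item\label{itm:div-arc}
Every divisor $E$ over $X$ has an arc $\gamma_E$ over some field $F$ such that $\ord_{\gamma_E}=\ord_E$ and such that $T=\{\partial x(\gamma_E)\mid\partial\in\Der_kF\}$ is an $F[[t]]$-submodule of $F[[t]]^n$ of colength $a_E(X)+\rho(\gamma_E)$. In particular $a_k(\gamma_E)=a_E(X)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (\ref{itm:arc-div}), the arc $x(\gamma)$ of $\bA^n$ is the generic point of an irreducible closed cylinder of codimension $\codim_k\gamma$ which does not dominate $\bA^n$. By \cite[theorems~2.1,~2.7]{ELM04}, the valuation of such a cylinder is of the form $b'\ord_{E'}$ with $b'a_{E'}(\bA^n)$ at most its codimension. The extension $\ord_\gamma$ to $k(X)$ is again divisorial, and the ramification formula gives $b'a_{E'}(\bA^n)=ba_E(X)+\rho(\gamma)$.

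In (\ref{itm:div-arc}), take \'etale coordinates $\xi_1,\ldots,\xi_n$ at a general point of $E$ on a smooth model such that $\xi_1$ defines $E$. Define $\gamma_E$ by $\xi_1=\sum_{i\ge1}c_{1i}t^i$ and $\xi_h=\sum_{i\ge0}c_{hi}t^i$ for $h\ge2$, with algebraically independent $c_{hi}$. The vectors $\partial\xi(\gamma_E)$ fill up $tF[[t]]\oplus F[[t]]^{n-1}$. Then $T$ is the image of this module by the Jacobian matrix $\partial x/\partial\xi$, whose determinant has order $a_E(X)-1+\rho(\gamma_E)$.
\end{proof}

We quote two theorems. A rational curve $\bP^1\to U$ on a smooth variety is \textit{free} if it is non-constant and the pull-back of the tangent bundle $\cT_U$ is nef.

\begin{theorem}[{Z.~Xu \cite[theorem~1.1]{Xu}; see also \cite[corollary~6.2]{CT}}]\label{thm:free}
The smooth locus of a klt Fano variety of positive dimension contains a free rational curve.
\end{theorem}

\begin{theorem}[{Abramovich--Denef--Karu \cite[theorem~1.1]{ADK13}}]\label{thm:toroidal}
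Let $V\to B$ be a dominant morphism of varieties and let $Z$ be a proper closed subset of $V$. Then there exist projective birational morphisms $\tilde V\to V$ and $\tilde B\to B$ from smooth varieties and simple normal crossing divisors $\Sigma\subset\tilde V$ and $\Theta\subset\tilde B$ such that the induced map $f\colon(\tilde V,\Sigma)\to(\tilde B,\Theta)$ is a toroidal morphism and such that $\tilde V\setminus\Sigma$ is mapped isomorphically onto an open subset of $V\setminus Z$.
\end{theorem}

From the toroidal property we only need that $f^{-1}(\Theta)\subset\Sigma$ and that there is an exact sequence of vector bundles
\begin{equation}\label{eqn:log}
0\to f^*\Omega_{\tilde B}(\log\Theta)\to\Omega_{\tilde V}(\log\Sigma)\to\Omega^{\log}_{\tilde V/\tilde B}\to0.
\end{equation}

\section{Deformation of arcs}\label{sct:deform}
When an arc is deformed, the zero of $\delta$ at $t=0$ may split into several zeros. We record such deformations in a scheme of finite type. The construction is adapted from Drinfeld's \cite{Dr}. For the factorisation property of such models, compare \cite{BNS16}.

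Let $e,N\in\bN$. For a $k$-algebra $A$, consider the triples $(q,x,y)$ such that $q\in A[t]$ is monic of degree $e$ and such that, with $p=t^Nq^r$,
\begin{gather*}
x\in(A[t]/(pq^2))^n,\qquad y\in A[t]/(pq),\\
\frac{\partial G}{\partial Y}(x,y)\equiv qu\bmod pq\ \ \textrm{for a unit $u$ in $A[t]/(p)$},\qquad G(x,y)\equiv0\bmod pq^2.
\end{gather*}
The first congruence makes the second independent of the representative of $y$. These triples are the $A$-points of an affine scheme of finite type over $k$. We write $W_{e,N}$ for its reduction. The translations of $t$ act on $W_{e,0}$.

Let $P$ be a point of $W_{e,N}$ with values in an algebraically closed field $F$ and let $t_j$ be a root of $p$. Lift $x$ and $y$ to $F[[t-t_j]]$. Then
\[
G(x,y+pqv)=pq^2\bigl(c+uv+pv^2H(v)\bigr)
\]
for some $c$, a unit $u$ and a polynomial $H$. By Hensel's lemma, $G(x,Y)$ has a unique root congruent to $y$ modulo $pq$. This gives an arc of $X$ in the variable $t-t_j$, along which $\delta$ has the same order as $q$. We call these arcs, one for each root of $p$, \textit{the arcs of} $P$. They depend on the lifts of $x$. They are \textit{generic} if we enlarge $F$ and choose the new coefficients of $x$ to be independent indeterminates. Conversely, an arc $\gamma$ with $\ord_\gamma\delta=e$ defines a point $[\gamma]$ of $W_{e,0}$ with $q=t^e$.

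\begin{lemma}\label{lem:W}
\begin{enumerate}
\item\label{itm:W-fn}
Every $f\in\sO(X)$ defines an element of $\sO(W_{e,N})[t]/(p)$ whose value at each point $P$ is given by evaluating $f$ on the arcs of $P$.
\item\label{itm:W-rho}
The sum $\rho(P)$ of $\rho(\gamma)$ over the arcs $\gamma$ of $P$ is a well-defined and locally constant function on $W_{e,N}$.
\item\label{itm:W-prod}
The open subset of $W_{e',N}\times W_{e'',0}$ on which $t^Nq'$ and $q''$ are coprime has an \'etale morphism to $W_{e'+e'',N}$, which takes the union of the arcs.
\item\label{itm:W-codim}
Let $P$ be an $F$-point with $q=t^e$, where $N+e>0$, and let $\gamma$ be its generic arc. Then $\codim_L\gamma=nN+\nu e-\trdeg_LL(P)$ for $k\subset L\subset F$, where
\[
\nu=n(r+2).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{itm:W-fn})
Write $\delta f$ as a polynomial $g(x,y)$. It defines a class modulo $pq$. This class is divisible by $q$ at every point, hence on the reduced scheme $W_{e,N}$. The required element is $u^{-1}g/q$.

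(\ref{itm:W-rho})
Since $R$ divides $\delta^r$, the order of $R$ on each arc is at most that of $p$. Thus $r\rho(P)=\dim_FF[t]/(p,R)$, which is an upper semi-continuous function of $P$ by (\ref{itm:W-fn}). The same argument applies to $\delta^r/R$, and the two functions add up to $re$.

(\ref{itm:W-prod})
By the Chinese remainder theorem, this is a base change of the multiplication $(q',q'')\mapsto q'q''$, which is \'etale at coprime pairs.

(\ref{itm:W-codim})
The map $(q,x,y)\mapsto(q,x)$ has finite fibres, because $G(x,Y)$ has finitely many roots for a given lift of $x$. Hence $L(P)$ is algebraic over the field generated over $L$ by the $nN+\nu e$ coefficients of $x$.
\end{proof}

We write $\dim_P$ for the greatest dimension of an irreducible component through $P$.

\begin{lemma}\label{lem:upper}
Every point $P$ of $W_{e,0}$ satisfies $\dim_PW_{e,0}\le\nu e-\rho(P)$.
\end{lemma}

\begin{proof}
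As $\rho$ is locally constant, we may take $P$ to be a geometric generic point of a component. Write $q=\prod_j(t-t_j)^{e_j}$. Let $P_j\in W_{e_j,0}$ be the factor of $P$ at $t_j$, translated to $t=0$, and let $\gamma_j$ be its generic arc. By Lemmata~\ref{lem:W}(\ref{itm:W-codim}) and~\ref{lem:arc}(\ref{itm:arc-div}),
\[
\trdeg_kk(P_j)=\nu e_j-\rho(\gamma_j)-a_k(\gamma_j)\le\nu e_j-\rho(\gamma_j)-1.
\]
The lemma follows because $P$ is determined by the $t_j$ and the $P_j$.
\end{proof}

\begin{definition}
A point $P$ of $W_{e,0}$ is \textit{mobile} if $\dim_PW_{e,0}=\nu e-\rho(P)$. An arc $\gamma$ is \textit{mobile} if $[\gamma]$ is. A divisorial valuation $v=b\ord_E$ of $k(X)$ is \textit{mobile} if every arc $\gamma$ with $\ord_\gamma=v$ is.
\end{definition}

A specialisation of a mobile point is mobile. By Lemma~\ref{lem:W}(\ref{itm:W-prod}), a point is mobile if all its arcs are.

A \textit{wedge} is a morphism $\varphi\colon\Spec F[[t,\lambda]]\to X$ whose restriction to $\lambda=0$ is an arc $\gamma$. By Weierstrass preparation, $\delta(\varphi)$ is a unit times a distinguished polynomial $q\in F[[\lambda]][t]$ of degree $e=\ord_\gamma\delta$. Hence $\varphi$ defines an $F[[\lambda]]$-point of $W_{e,N}$ for every $N$. Let $K$ be the algebraic closure of $F((\lambda))$. The expansions of $\varphi$ at the roots $t_j\in K$ of $q$ are arcs over $K$, which we call the \textit{branches} of $\varphi$. When $N=0$, they are arcs of the geometric generic point of $\Spec F[[\lambda]]$, which specialises to $[\gamma]$. Therefore
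\begin{equation}\label{eqn:wedge}
\textit{$\gamma$ is mobile if all branches of $\varphi$ are mobile.}
\end{equation}

\begin{lemma}\label{lem:smooth}
\begin{enumerate}
\item\label{itm:smooth-div}
For a prime divisor $E$ on $X$, the valuation $\ord_E$ is mobile.
\item\label{itm:smooth-cover}
Let $U\to X$ be a dominant morphism from a smooth variety of dimension $n$ such that $\ord_D|_{k(X)}$ is mobile for every prime divisor $D$ on $U$. Then every arc of $X$ that lifts to $U$ is mobile.
\end{enumerate}
\end{lemma}

\begin{proof}
(\ref{itm:smooth-div})
We may assume that $e=\ord_E\delta$ is positive. Since $a_k(\gamma_E)=1$, the closure of $[\gamma_E]$ has dimension at least $\nu e-\rho(\gamma_E)-1$. Its translates sweep out an irreducible set of dimension greater by one. The jets of $\gamma_E$ are generic among the jets centred on $E$ in the smooth locus of $X$. Hence this set contains $[\gamma]$ for every arc $\gamma$ with $\ord_\gamma=\ord_E$.

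(\ref{itm:smooth-cover})
Let $\gamma$ be the lifted arc, defined over $F$, and let $\xi=(\xi_1,\ldots,\xi_n)$ be \'etale coordinates at $\gamma(0)$. Adjoin two vectors $c_0,c_1$ of $n$ indeterminates to $F$ and define a wedge in $U$ by $\xi=\xi(\gamma)+\lambda(c_0+c_1t)$. Consider the branch at $t_j\in K$. The $2n$ partial derivatives with respect to the indeterminates act coefficientwise on the field $K$ of Puiseux series. Their $K$-linear combinations $\partial$ with $\partial t_j=0$ form a space of dimension at least $2n-1$. Such a $\partial$ sends the first-order jet of the branch to $\lambda(\partial c_0+t_j\partial c_1,\partial c_1)$. Thus the jet has transcendence degree at least $2n-1$ over $k$.

The jet lies in the restriction of the tangent bundle of $U$ to the divisor $\delta=0$, which has dimension $2n-1$. Hence the branch meets a component $D$ transversally at its generic point. It induces $\ord_D$ and is mobile by assumption. Now apply (\ref{eqn:wedge}).
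\end{proof}

\section{Mobility of divisible arcs}
The aim of this section is the following theorem. We shall not need any control of the integer $b$.

\begin{theorem}\label{thm:mobile}
There exists a positive integer $b$ such that an arc $\gamma$ of $X$ is mobile whenever $\ord_\gamma f\in b\bN\cup\{\infty\}$ for all $f\in\sO(X)$.
\end{theorem}

\begin{example}
Some divisibility is necessary. The exceptional divisor $E$ of the blow-up of $X=\bA^3/\{\pm1\}$ at the singular point has $a_E(X)=3/2$. By Lemma~\ref{lem:arc}(\ref{itm:div-arc}), $\rho(\gamma_E)$ is not an integer, so $\gamma_E$ is not mobile.
\end{example}

We first construct wedges from a plt blow-up.

\begin{lemma}\label{lem:plt}
Let $\pi\colon U'\to U$ be a projective birational morphism to an affine log terminal variety. Suppose that its exceptional locus is a $\bQ$-Cartier prime divisor $D$, that $(U',D)$ is plt and that $-D$ is ample. Then there exists a positive integer $b$ such that every $\gamma\colon\Spec F[[t]]\to U$ with $\ord_\gamma=b\ord_D$ is the restriction to $\lambda=0$ of a morphism $\varphi\colon\Spec F[[t,\lambda]]\to U$ which maps all non-closed points into the smooth locus of $U$.
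\end{lemma}

\begin{proof}
\textit{Step}~1.
Let $V=\Spec_{U'}\bigoplus_{m\in\bZ}\sO_{U'}(-mD)$, on which $\bG_m$ acts with weight $m$ on the $m$-th summand. The geometric fibres of $V\to U'$ are orbits, and over $U'\setminus D$ it is the trivial $\bG_m$-bundle. The section $1$ of $\sO_{U'}(D)$ is a function $\vartheta$ of weight $-1$. Let $V_0$ be its zero scheme. Locally $V$ is a free cyclic quotient of the product of $\bG_m$ with the index-one cover associated with $D$. Hence $(V,V_0)$ is plt and $V_0$ is normal.

Let $Q$ be the geometric generic fibre of $D\to\pi(D)$, which has positive dimension, and let $V_Q$ be the corresponding fibre of $V_0$. The different $\Delta_Q$ makes $(Q,\Delta_Q)$ klt, and $-(K_Q+\Delta_Q)\sim_\bQ a_D(U)H$ for the ample $\bQ$-divisor $H=-D|_Q$. Thus $V_Q$ is the complement of the vertex in the orbifold cone $C=\Spec\bigoplus_{m\ge0}H^0(Q,\lfloor mH\rfloor)$, and $C$ is klt. See \cite{Ko04} and \cite[section~2.4]{LX20} for this standard construction. Let $\bG_m$ act on $C\times\bA^1$ with weight one on $\bA^1$. The action is free in codimension one, so the projective cone $\bar C=((C\times\bA^1)\setminus0)/\bG_m$ is klt. It is Fano, since $-K_{\bar C}$ is $\bQ$-linearly equivalent to $a_D(U)+1$ times the divisor at infinity.

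Let $C^\circ\subset\bar C$ be the quotient of the locus in $V_Q\times\bA^1$ of smooth points with trivial stabiliser. Its complement has codimension at least two. A general deformation of a free curve avoids such a set \cite[II.3.7]{Ko96}. By Theorem~\ref{thm:free}, there is therefore an irreducible family of free curves $\bP^1\to C^\circ$ for which the evaluation at $(1:0)$ is dominant. Let $b>0$ be their degree with respect to the divisor at infinity.

\textit{Step}~2.
Let $\gamma$ be as in the statement. Sending a local section $h$ of $\sO_{U'}(-mD)$ to the coefficient of $t^{bm}$ in $h(\gamma)$ defines an $F$-point $v$ of $V_0$ over the generic point of $D$. We regard it as a point of $V_Q$ over the generic point of $Q$. Choose a curve in the family, defined over $F$, whose value at $(1:0)$ has the same image in $Q$ as $v$. Lift it to the $\bG_m$-bundles and project to $V_Q$. We obtain a morphism
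\[
\psi_0\colon\bA^2_F\setminus0\to V_0,\qquad\psi_0(ct,c\lambda)=c^b\cdot\psi_0(t,\lambda),\qquad\psi_0(1,0)=v,
\]
into the smooth locus of $V_0$. In particular, $\vartheta\colon V\to\bA^1$ is smooth along its image.

The equivariant bundle $\psi_0^*\cT_{V_0}$ descends to a bundle $\cN$ on $\bP^1_F$, which is nef. Indeed, the tangent bundle of $V_Q\times\bA^1$ descends to an extension of $\cT_{C^\circ}$ by the trivial line bundle, $\cT_{V_Q}$ is a quotient of it, and the normal bundle of $V_Q$ in $V_0$ is trivial.

Let $\theta$ be a variable of weight $-1$, and let $\bG_m$ now act on $V$ through $c\mapsto c^b$. On the line $\lambda=0$, the rule
\[
h\mapsto\theta^{-bm}h(\gamma(\theta t))\qquad\textrm{for $h\in\sO_{U'}(-mD)$}
\]
extends $\psi_0$ equivariantly to all orders in $\theta$, and it sends $\vartheta$ to $\theta^b$. We construct compatible equivariant morphisms
\[
\psi_i\colon(\bA^2_F\setminus0)\times_F\Spec F[\theta]/(\theta^{i+1})\to V
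\]
which send $\vartheta$ to $\theta^b$ and agree with this rule on $\lambda=0$. Suppose that $\psi_{i-1}$ is given. The smoothness of $\vartheta$ provides such extensions on the affine slices $t=1$ and $\lambda=1$, and hence on the open sets $t\neq0$ and $\lambda\neq0$. Two local extensions differ by $\theta^i$ times a section of $\cN(i)$ vanishing at $(1:0)$. The obstruction to gluing lies in $H^1(\bP^1_F,\cN(i-1))=0$.

\textit{Step}~3.
The $\psi_i$ pull back $f\in\sO(U)$ to a series $\sum_if_i\theta^i$, where $f_i$ is a form of degree $i$ in $t,\lambda$. The homomorphism $f\mapsto\sum_if_i$ defines $\varphi$, which restricts to $\gamma$.

Let $Z$ be the closure in $U'$ of the singular locus of $U'\setminus D$. Since $V$ is singular over $Z$, the image of $\psi_0$ in $U'$ misses $Z$. For sufficiently divisible $m>0$, the sections $h$ of $\sO_{U'}(-mD)$ vanishing on $Z$ generate this line bundle outside $Z$. As functions on $U$, they vanish on $\pi(D)\cup\pi(Z)$, which contains the singular locus. The series $h(\varphi)$ has order at least $bm$, and its part of degree $bm$ is the pull-back by $\psi_0$ of $h$ regarded as a function of weight $m$ on $V$. These forms have no common zero on $\bP^1_F$. Hence the series $h(\varphi)$ generate a $(t,\lambda)$-primary ideal.
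\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:mobile}}]
\textit{Step}~1.
Take a projective log resolution $Y\to X$ which is isomorphic over the smooth locus, with exceptional divisors $E_1,\ldots,E_h$. Over $X$, the divisor $K_Y+\sum_iE_i$ is $\bQ$-linearly equivalent to $\sum_ia_{E_i}(X)E_i$, all of whose coefficients are positive. Thus the $(K_Y+\sum_iE_i)$-MMP over $X$ with ample scaling terminates and contracts every $E_i$ \cite[theorem~3.4]{Bi12}. We number the divisors so that $E_h$ is contracted first and $E_1$ last. By induction on $j$, we shall find a positive integer $b_j$ such that $b_j\ord_{E_j}$ is mobile.

Let $Y'\to Y''$ be the step which contracts $E_j$. The pairs $(Y',\sum_{i\le j}E_i)$ and $(Y'',\sum_{i<j}E_i)$ are $\bQ$-factorial dlt, and $-E_j$ is ample over $Y''$. Set $\Delta=\sum_{i<j}(1-b_i^{-1})E_i$. Then $(Y',E_j+\Delta)$ is plt and $(Y'',\Delta)$ is klt. Shrink $Y''$ to an affine neighbourhood of the generic point of the centre of $E_j$ on which a positive multiple $r_iE_i$ is the divisor of a function $g_i$ for each $i<j$. Let $U'\to U$ be the normalisation of $Y'\to Y''$ in the abelian extension generated by the roots $g_i^{1/(r_ib_i)}$.

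The cover $U\to Y''$ has ramification index $b_i$ over $E_i$ and is unramified over all other prime divisors. By \cite[proposition~5.20]{KM98}, $U$ is log terminal and $(U',D)$ is plt for the reduced inverse image $D$ of $E_j$. The divisor $D$ is proportional to the pull-back of $E_j$, so $-D$ is ample. The components of $D$ are disjoint, and so are their images because the fibres of $U'\to U$ are connected. After shrinking $U$, we may assume that $D$ is prime.

Let $b$ be the integer in Lemma~\ref{lem:plt} and define $b_j$ by $b\ord_D|_{k(X)}=b_j\ord_{E_j}$. Let $\gamma$ be an arc of $X$ with this valuation. The extension of the local rings along $E_j$ and $D$ is, \'etale locally, the extraction of a root of a uniformiser. Hence $\gamma$ lifts to $U$ with valuation $b\ord_D$. Lemma~\ref{lem:plt} extends it to a wedge whose branches lie in the smooth locus of $U$. A prime divisor on $U$ induces on $k(X)$ either $b_i\ord_{E_i}$ with $i<j$ or the order along a prime divisor on $X$. These are mobile by induction and by Lemma~\ref{lem:smooth}(\ref{itm:smooth-div}). Thus the branches are mobile by Lemma~\ref{lem:smooth}(\ref{itm:smooth-cover}), and so is $\gamma$ by (\ref{eqn:wedge}).

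\textit{Step}~2.
We show that $b=b_1\cdots b_h$ has the required property. Let $\gamma$ be as in the theorem and lift it to $Y$. Take local equations $\xi_i$ of those $E_i$ which pass through $\gamma(0)$. Since $Y\to X$ is isomorphic at the generic point of $\gamma$, each $\xi_i$ is a quotient of two elements of $\sO(X)$ which are non-zero on $\gamma$. Hence $b_i$ divides $\ord_\gamma\xi_i$, and $\gamma$ lifts to the smooth local cover of $Y$ obtained by adjoining the $\xi_i^{1/b_i}$. Lemma~\ref{lem:smooth} applies to this cover.
\end{proof}

\section{Specialisation of arcs}\label{sct:special}
We split the coordinates as $x=(z,x')$, where $x'$ consists of $m$ coordinates and $z$ of the other $n-m$. The next proposition considers a family of arcs parametrised by $\varepsilon$ which may collapse into the singular locus at $s=0$. It produces an equally large family which satisfies the limiting contact conditions.

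\begin{proposition}\label{prp:special}
Let $F\supset k$ be algebraically closed and let $\Phi$ be a $k$-morphism $\Spec F[[t,s,\varepsilon_1,\ldots,\varepsilon_m]]\to X$. Suppose that $z(\Phi)=\zeta(t,s)$ is independent of $\varepsilon$ and that, up to units and powers of $s$,
\[
\delta(\Phi)=t^{e'},\qquad R(\Phi)=t^{r\rho_0},\qquad\det\frac{\partial x'(\Phi)}{\partial\varepsilon}=t^\alpha.
\]
Let $g_j\in\sO(X)\otimes_kF[[t,s]]$ be finitely many elements and suppose that $t^{d_j}$ divides $g_j(\Phi)$, where $d_j\in\bN$. Let $M>(r+2)e'+\max_jd_j$ be an integer. Then there exists an arc $\gamma'$ over an extension of $F$ such that
\begin{gather*}
z(\gamma')\equiv\zeta(t,0)\bmod t^M,\qquad\ord_{\gamma'}(g_j|_{s=0})\ge d_j,\\
a_F(\gamma')\le(n-m)M+\alpha-\rho_0.
\end{gather*}
\end{proposition}

\begin{proof}
\textit{Step}~1.
Take a multiple $a\ge M$ of the integer in Theorem~\ref{thm:mobile}, and substitute
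\[
s=(t-\lambda)^a
\]
in $\Phi$, $\zeta$ and $g_j$. The restriction of $\Phi$ to $\varepsilon=0$ is then a wedge $\varphi$ with $q=t^{e'}(t-\lambda)^{e''}$ for some $e''$. Set $e=e'+e''$ and $N=M-(r+2)e'$. Define a closed subset $Z$ of $W_{e,N}\times\Spec F[[\lambda]]$ by
\begin{equation}\label{eqn:Z}
t^{e'}\mid q,\qquad z\equiv\zeta\bmod t^M,\qquad g_j\equiv0\bmod t^{d_j}.
\end{equation}
The second condition makes sense because the first implies that $t^M\mid pq^2$. The third makes sense by Lemma~\ref{lem:W}(\ref{itm:W-fn}), as $d_j<N$. The wedge $\varphi$ defines a section of $Z\to\Spec F[[\lambda]]$.

\textit{Step}~2.
Over the algebraic closure $K$ of $F((\lambda))$, the section factorises into a point $P'\in W_{e',N}$ at $t=0$ and a point $P''\in W_{e'',0}$ at $t=\lambda$. Note that $\rho(P')=\rho_0$. A non-zero element of $F[[t,s]]$ of order $i$ in $s$ acquires order $ai$ at $t=\lambda$. Hence $P''$ is mobile by Theorem~\ref{thm:mobile}, or trivially if $e''=0$. It lies on a component $Z''$ of $W_{e'',0}\otimes K$ of dimension $\nu e''-\rho(P'')$.

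To deform $P'$, substitute $\varepsilon_h=\sum_{i<M}c_{hi}t^i$ in $\Phi$, where the $c_{hi}$ are variables, and set $A=K[[c_{hi}]]$. Since $s$ is a unit in $K[[t]]$, we obtain an $A$-point of $W_{e',N}$ with $q=t^{e'}$ which satisfies (\ref{eqn:Z}). The closure $Z'$ of its image in $W_{e',N}\otimes K$ is irreducible and contains $P'$. The differential at $c=0$ of the map $c\mapsto x'\bmod t^M$ is the endomorphism of $(K[t]/(t^M))^m$ given by the matrix $\partial x'(\Phi)/\partial\varepsilon$. Its rank is at least $mM-\alpha$. Thus $\dim Z'\ge mM-\alpha$.

The conditions (\ref{eqn:Z}) involve only the factor at $t=0$. Hence the \'etale morphism in Lemma~\ref{lem:W}(\ref{itm:W-prod}) maps a neighbourhood of $(P',P'')$ in $Z'\times Z''$ into the geometric generic fibre of $Z$. By the upper semi-continuity of the local dimension of fibres, the closed fibre of $Z$ has a component which meets the section and has dimension at least
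\[
mM-\alpha+\nu e''-\rho(P'').
\]

\textit{Step}~3.
Let $P$ be a geometric generic point of this component. Factorise it into $P_0\in W_{e_0,N}$ with $q=t^{e_0}$ and $P_1\in W_{e-e_0,0}$ with $q(0)\neq0$. Lemma~\ref{lem:upper} and the local constancy of $\rho$ give
\[
\trdeg_FF(P_1)\le\nu(e-e_0)-\rho(P_1),\qquad\rho(P_0)+\rho(P_1)=\rho_0+\rho(P'').
\]
Consequently
\[
\trdeg_FF(P_0)\ge mM-\alpha+\nu(e_0-e')+\rho_0-\rho(P_0).
\]
Let $\gamma'$ be the generic arc of $P_0$. By Lemma~\ref{lem:W}(\ref{itm:W-codim}) and the equality $nN+\nu e'=nM$,
\[
a_F(\gamma')=nN+\nu e_0-\trdeg_FF(P_0)-\rho(P_0)\le(n-m)M+\alpha-\rho_0.
\]
The arc satisfies (\ref{eqn:Z}) at $\lambda=0$, where $s=t^a\equiv0$ modulo $t^M$. This gives the remaining assertions.
\end{proof}

\section{Substitution of divisors}\label{sct:substitute}
Let $\fa$ be an $\bR$-ideal on a chart $X$ and let $E$ be a divisor over $X$. We call a divisor $E'$ over $X$ a \textit{substitute} for $E$ if $c_X(E')\subset c_X(E)$ and if $a_{E'}(X,\fa)$ is at most $a_E(X,\fa)$ or is negative. This relation is reflexive and transitive.

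\begin{theorem}\label{thm:substitute}
Let $\fC$ be a bounded set of charts and let $I\subset\bR_{>0}$ be a DCC set. Then there is an integer $l$ such that for all $X\in\fC$ and all $\bR$-ideals $\fa\in I$ on $X$, every divisor over $X$ has a substitute $E'$ with $a_{E'}(X)\le l$.
\end{theorem}

\begin{proof}
\textit{Step}~1.
Suppose that the theorem is false. Replacing divisors by substitutes of least log discrepancy with respect to the chart, we obtain a sequence $(X_i,\fa_i,E_i)$ such that $a_{E_i}(X_i)$ diverges and such that $E_i$ has no substitute $E'$ with $a_{E'}(X_i)<a_{E_i}(X_i)$. These properties persist when we delete from $\fa_i$ the factors of order zero along $E_i$.

Take a closed point $o$ in the centre of $E_i$. The order of vanishing at $x(o)\in\bA^n$ extends to a valuation of $k(X_i)$ centred at $o$. By the ramification formula, the corresponding divisor has log discrepancy at most $n(\mu+1)$ with respect to $X_i$. It would be a substitute if the exponents of $\fa_i$ added up to more than $n(\mu+1)$. Hence the exponents and their number are bounded. Passing to a subsequence, we assume that $n$, $r$, $\mu$ are constant and that $\fa_i=\prod_{j=1}^J\fa_{ij}^{\sigma_{ij}}$, where each sequence $\{\sigma_{ij}\}_i$ is non-decreasing and bounded.

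From now on we omit the index $i$, pass to subsequences freely and take $i$ to be large. Let $\fa_0$ be the ideal of $c_X(E)$. Let $\gamma=\gamma_E$, $F$ and $T$ be as in Lemma~\ref{lem:arc}(\ref{itm:div-arc}), and let
\[
\kappa=a_E(X)+\rho(\gamma)
\]
be the colength of $T$. It diverges, and $\kappa/a_E(X)$ is bounded by the boundedness of $\fC$. We shall derive a contradiction by finding a substitute $E'$ with $a_{E'}(X)=o(\kappa)$.

\textit{Step}~2.
We separate the thick directions from the thin ones. Let $t^{w_1},\ldots,t^{w_n}$ be the elementary divisors of $T\subset F[[t]]^n$, where $w_1\le\cdots\le w_n$ and $\sum_hw_h=\kappa$. We may assume that each $w_h/\kappa$ converges. Let $m\ge1$ be the number of positive limits and set
\[
\kappa_0=w_1+\cdots+w_{n-m}=o(\kappa),\qquad w=w_{n-m+1}.
\]
Since $w/\kappa$ has a positive limit, there is a positive integer $d$ independent of $i$ such that $\sigma_jdw>\kappa$ for $1\le j\le J$.

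The least order of a minor of size $n-m$ in a basis matrix of $T$ is $\kappa_0$. Hence we can split $x=(z,x')$, in the same way for all $i$, so that the projection $T_z$ of $T$ to the $n-m$ coordinates $z$ has colength $\kappa_0$. In particular, for all $M$,
\begin{equation}\label{eqn:z}
\trdeg_kk(z(\gamma)\bmod t^M)\ge(n-m)M-\kappa_0.
\end{equation}
Let $L$ be the algebraic closure in $F$ of the field generated over $k$ by the coefficients of $z(\gamma)$. The kernel of $T\to T_z$ is
\[
T'=\{\partial x'(\gamma)\mid\partial\in\Der_LF\},
\]
and it has colength $\kappa-\kappa_0$ in $F[[t]]^m$. The image of $T$ modulo $t^w$ has dimension $(n-m)w-\kappa_0$, and that of $T_z$ has at least this dimension. Thus $T'\subset t^wF[[t]]^m$. This means that $x'(\gamma)\equiv\bar x$ modulo $t^w$ for some $\bar x\in L[t]^m$.

Write an element of $\fa_j$, for $0\le j\le J$, as a $k[x]$-linear combination of $1,y_1,\ldots,y_\mu$. Substitute $z(\gamma)$ for $z$ and discard the terms of degree at least $d$ in $x'-\bar x$. The result is a polynomial over $L[[t]]$ of degree less than $d$ in $x'$ and at most one in $y_1,\ldots,y_\mu$. Such polynomials form a free $L[[t]]$-module of rank independent of $i$. Hence the submodule spanned by all the results has a fixed number of generators $g_{jh}$. Define the ideal
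\[
\fb_j=(g_{jh})_h+(x'-\bar x)^d\subset L[[t]][x',y_1,\ldots,y_\mu].
\]
By construction,
\begin{equation}\label{eqn:b}
\ord_\gamma\fb_j\ge\min\{\ord_E\fa_j,dw\}.
\end{equation}
Moreover, every arc $\gamma'$ over an extension of $F$ with $z(\gamma')\equiv z(\gamma)$ modulo $t^M$ satisfies
\begin{equation}\label{eqn:a}
\ord_{\gamma'}\fa_j\ge\min\{\ord_{\gamma'}\fb_j,M\}.
\end{equation}

\textit{Step}~3.
We put these data in one family. Let $S$ be the affine space of the coefficients of the equations of the charts and of the polynomials representing $\delta$ and $R$. Let $B_0$ be the product of $S$ with the affine space whose coordinates stand for $z$, $\bar x$ and the coefficients of the $g_{jh}$. Let $V_0\subset B_0\times\bA^{m+\mu}$ be defined by the equations of the charts. It carries functions $\delta$, $R$ and universal ideals $\fB_j$. The arc $\gamma$ lifts to $\tilde\gamma\colon\Spec F[[t]]\to V_0$ with $\ord_{\tilde\gamma}\fB_j=\ord_\gamma\fb_j$. The projection of $\tilde\gamma$ to $B_0$ is defined over $L[[t]]$, and its projection to $S$ is the closed point $[X]$ given by the chart.

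Let $V$ be minimal among the closed subsets of $V_0$ containing $\tilde\gamma$ for infinitely many $i$, and keep only those $i$. Then $V$ is a variety, and a proper closed subset of $V$ contains $\tilde\gamma$ for only finitely many $i$. Let $B$ be the closure of its image in $B_0$.

Choose $\partial_1,\ldots,\partial_m\in\Der_LF$ such that the $\partial_hx'(\gamma)$ form a basis of $T'$. At the generic point of $\tilde\gamma$, the differentials of the $m$ coordinates $x'$ generate $\Omega_{V/B}$ because $\delta\neq0$ there. They are independent, as one sees by applying the $\partial_h$. Hence they form a basis of $\Omega_{V/B}$ on a dense open subset of $V$. Also $\delta$, $R$ and the $\fB_j$ are non-zero on $V$, since $x'(\gamma)\neq\bar x$.

Blow up the $\fB_j$ and apply Theorem~\ref{thm:toroidal}. We obtain a toroidal model $f\colon(\tilde V,\Sigma)\to(\tilde B,\Theta)$ of $V\to B$, independent of $i$, on which the $\fB_j$ are invertible. We may assume that $\Sigma=\sum_h\Sigma_h$ supports the divisors of $\delta$, $R$, $\fB_j$ and of the section $dx'$ of $\det\Omega^{\log}_{\tilde V/\tilde B}$, where $dx'$ is the exterior product of the above differentials. An effective divisor $\sum_hc_h\Sigma_h$ defines the linear form $u\mapsto\sum_hc_hu_h$ in a vector $u=(u_h)_h$. We write
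\[
e(u),\qquad r\rho(u),\qquad\beta_j(u),\qquad\alpha(u)
\]
for the forms defined by $\delta$, $R$, $\fB_j$ and $dx'$ respectively, and set
\[
\ell(u)=\alpha(u)-\rho(u)-\sum_{j=1}^J\sigma_j\beta_j(u).
\]
The coefficients of $\ell$ are bounded and non-increasing in $i$.

\textit{Step}~4.
Lift $\tilde\gamma$ to $\tilde V$ and let $u_h<\infty$ be its contact order with $\Sigma_h$. Its projection to $\tilde B$ is still defined over $L[[t]]$. The derivations $\partial_1,\ldots,\partial_m$ kill $L$ and do not lower orders, so they define homomorphisms $\tilde\gamma^*\Omega^{\log}_{\tilde V/\tilde B}\to F[[t]]$. The value of $dx'$ on them has order $\kappa-\kappa_0$. Thus $\alpha(u)\le\kappa-\kappa_0$. Since $\rho(u)=\rho(\gamma)$, we obtain
\[
\kappa_0+\alpha(u)-\rho(u)\le a_E(X).
\]
If $\ord_E\fa_j\le dw$ for all $j\ge1$, then (\ref{eqn:b}) gives $\kappa_0+\ell(u)\le a_E(X,\fa)$. Otherwise $\sigma_j\beta_j(u)>\kappa\ge a_E(X)$ for some $j\ge1$, and $\kappa_0+\ell(u)<0$.

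We may assume that each $u_h/\kappa$ converges in $[0,\infty]$. Let $\Lambda$ be the set of the indices $h$ for which the limit is not zero. We claim that there is an integral vector $u'=o(\kappa)$, with $u'_h=u_h$ for $h\notin\Lambda$ and $u'_h\ge1$ for $h\in\Lambda$, such that
\begin{equation}\label{eqn:ell}
\kappa_0+\ell(u')\le a_E(X,\fa)\qquad\textrm{or}\qquad\kappa_0+\ell(u')<0.
\end{equation}
If the coefficients of $\ell$ indexed by $\Lambda$ are non-negative for all $i$, then we take $u'_h=1$ for all $h\in\Lambda$, so that $\ell(u')\le\ell(u)$. If not, then by monotonicity the coefficient for some $h_0\in\Lambda$ stays below a negative constant. In this case we take $u'_h=1$ for the other $h\in\Lambda$. All the terms of $\kappa_0+\ell(u')$ except the one for $h_0$ are then $o(\kappa)$, and a suitable $u'_{h_0}=o(\kappa)$ makes the sum negative.

Note that $\beta_0(u')\ge1$, since $\beta_0(u)\ge1$ by (\ref{eqn:b}). Set
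\[
M=1+(r+2)e(u')+\max_{0\le j\le J}\beta_j(u')=o(\kappa).
\]
Then $M\le u_h$ for all $h\in\Lambda$.

\textit{Step}~5.
We construct a morphism $\Phi$ as in Proposition~\ref{prp:special} with contact orders $u'$ in $t$. Apply generic smoothness to the strata of $\tilde V$ and $\tilde B$ over the closure of the image of $V$ in $S$. It shows that their fibres over $[X]$ are smooth, that $\Sigma$ and $\Theta$ cut out simple normal crossing divisors on them, and that (\ref{eqn:log}) induces the same exact sequence for the fibres. In this step we replace $\tilde V$ and $\tilde B$ by these fibres, with scalars extended to $F$. Then $\tilde V$ maps to $X$.

Take \'etale coordinates $\xi_h$ at the closed point $v=\tilde\gamma(0)$ which consist of equations of the $\Sigma_h$ through $v$ and of units. Take coordinates $\eta_c$ at $f(v)$ in the same way. Each $f^*\eta_c$ is a unit times a monomial in the $\xi_h$. Introduce one variable $\varepsilon_h$ for each $\xi_h$ and define $\Psi\colon\Spec F[[t,s,\varepsilon]]\to\tilde V$, centred at $v$, by
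\[
\xi_h=
\begin{cases}
t^{u'_h}s(1+\varepsilon_h)&\textrm{for $h\in\Lambda$},\\
\xi_h(\tilde\gamma)(1+\varepsilon_h)&\textrm{otherwise}.
\end{cases}
\]
The ratios $\eta_c(\Psi)/\eta_c(\Psi|_{\varepsilon=0})$ are units, equal to one at $\varepsilon=0$. Their Jacobian matrix in $\varepsilon$ at the closed point is the matrix at $v$ of the injection in (\ref{eqn:log}). By the implicit function theorem, setting all the ratios equal to one expresses all but $m$ of the $\varepsilon_h$ as power series in $t$, $s$ and the remaining ones, which we rename $\varepsilon_1,\ldots,\varepsilon_m$. Let $\Phi$ be the restriction of $\Psi$ to this subscheme $\Spec F[[t,s,\varepsilon_1,\ldots,\varepsilon_m]]$.

The projection of $\Phi$ to $\tilde B$ is independent of $\varepsilon$. Hence $z$, $\bar x$ and the coefficients of the generators of $\fB_j$ pull back to elements of $F[[t,s]]$. At $s=0$ they agree modulo $t^M$ with their values on $\tilde\gamma$, because $\Phi|_{s=\varepsilon=0}\equiv\tilde\gamma$ modulo $t^M$. The generators of $\fB_j$ thus give elements of $\sO(X)\otimes_kF[[t,s]]$ whose values on $\Phi$ are divisible by $t^{\beta_j(u')}$. Up to units and powers of $s$, we have $\delta(\Phi)=t^{e(u')}$ and $R(\Phi)=t^{r\rho(u')}$. Relative to $F[[t,s]]$, the form $d\xi_h/\xi_h$ pulls back to $d\varepsilon_h/(1+\varepsilon_h)$. So $\Phi^*\Omega^{\log}_{\tilde V/\tilde B}$ is identified with the free module on $d\varepsilon_1,\ldots,d\varepsilon_m$, and $\det(\partial x'(\Phi)/\partial\varepsilon)$ is $t^{\alpha(u')}$ up to a unit and a power of $s$.

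\textit{Step}~6.
Proposition~\ref{prp:special} now provides an arc $\gamma'$ of $X$ such that
\begin{gather*}
z(\gamma')\equiv z(\gamma)\bmod t^M,\qquad\ord_{\gamma'}\fb_j\ge\beta_j(u'),\\
a_F(\gamma')\le(n-m)M+\alpha(u')-\rho(u').
\end{gather*}
By (\ref{eqn:a}), $\ord_{\gamma'}\fa_j\ge\beta_j(u')$ for $0\le j\le J$. In particular $\gamma'(0)\in c_X(E)$. For $M'\ge M$, the field $k(z(\gamma)\bmod t^M)$ is contained both in $F$ and in $k(x(\gamma')\bmod t^{M'})$. Hence (\ref{eqn:z}) gives
\[
a_k(\gamma')\le a_F(\gamma')-((n-m)M-\kappa_0)\le\kappa_0+\alpha(u')-\rho(u').
\]
By Lemma~\ref{lem:arc}(\ref{itm:arc-div}), $\ord_{\gamma'}=b\ord_{E'}$ for a positive integer $b$ and a divisor $E'$ such that
\[
a_{E'}(X)\le\kappa_0+\alpha(u')=o(\kappa),\qquad ba_{E'}(X,\fa)\le\kappa_0+\ell(u').
\]
By (\ref{eqn:ell}), $E'$ is a substitute for $E$. This is the desired contradiction.
\end{proof}

\section{Proof of theorems}
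It remains to pass from normal varieties to charts. For one threefold, a reduction to a terminal model is in \cite[section~3]{Kb}. We shall use the facts that the finite sums of elements of a DCC subset of $\bR_{>0}$ form a DCC set, and that so do the products of elements of two such subsets.

\begin{lemma}\label{lem:model}
Let $\fX$ and $I$ be as in the introduction. Then there exist a bounded set $\fC$ of charts and a DCC set $I'\supset I$ with the following property. Every member of $\fX$ is covered by open sets $X$ which admit a projective birational morphism $\pi\colon Y\to X$ such that
\begin{enumerate}
\item
$Y$ is open in a projective $\bQ$-factorial terminal variety $\bar Y$ which is covered by charts in $\fC$, and
\item
for every pair $(X,\Delta)$, the divisor $\Delta_Y=\pi^*(K_X+\Delta)-K_Y$ is effective, and if $\Delta\in I$, then it is the divisor of an $\bR$-ideal $\fd\in I'$ with invertible factors.
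\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step}~1.
Let $\cX\to S$ be the family which bounds $\fX$. By noetherian induction, we may assume that $S$ is a variety, shrink it and replace it by a finite cover. Treating the components of the geometric generic fibre separately and normalising, we may assume that the fibres $\bar X$ are normal projective varieties of dimension $n$. We deal with an arbitrary open subset $X$ of $\bar X$.

By \cite{BCHM10}, a resolution of the geometric generic fibre has a minimal model over that fibre. It is $\bQ$-factorial and terminal, and its canonical divisor is relatively nef. Cover it by finitely many charts. Spread out the model, its exceptional divisors, the charts and log resolutions of their functions $R$. After shrinking $S$, we have a flat family of terminal models $\pi\colon\bar Y\to\bar X$ covered by a bounded set of charts.

A very general $\bar Y$ is isomorphic as a scheme to the geometric generic one and hence is $\bQ$-factorial. In a flat projective family of terminal varieties, $\bQ$-factoriality is an open condition \cite[theorem~12.1.10]{KM92}. Thus we may assume that every $\bar Y$ is $\bQ$-factorial. The Cartier index of a $\bQ$-Cartier Weil divisor at a klt point is at most $n^n$ divided by the local volume \cite[corollary~1.4]{XZ21}, and the local volume takes finitely many values in a $\bQ$-Gorenstein family of klt singularities \cite[theorem~1.3]{X20}. Hence there is one positive integer $r$ such that $rD$ is Cartier for every Weil divisor $D$ on every $\bar Y$.

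\textit{Step}~2.
Let $E_j$ be the $\pi$-exceptional prime divisors and set $d_j=\dim\pi(E_j)$. Fix relatively very ample divisors $A$ and $H$ on the families of $\bar X$ and $\bar Y$. Let $C_j$ be the curve cut out on $E_j$ by $d_j$ general members of $\pi^*|A|$ and $n-2-d_j$ general members of $|H|$. It is contracted to general points of $\pi(E_j)$. The numbers $(E_i\cdot C_j)$ and $(K_{\bar Y}\cdot C_j)\ge0$ are constant in the family, and $(D\cdot C_j)\in r^{-1}\bN$ for every prime divisor $D\neq E_j$.

We keep only those $E_j$ whose centres meet $X$, for which there are finitely many possibilities. We claim that $D=\sum_je_jE_j$ is effective if $(D\cdot C_j)\le0$ for all $j$. This is the usual proof of the negativity lemma. Write $D=D^+-D^-$ with effective divisors without common components and suppose that $D^-\neq0$. Let $d$ be the greatest $d_j$ among the components of $D^-$. Cut $\bar Y$ down to a surface by $d$ general members of $\pi^*|A|$ and $n-2-d$ general members of $|H|$. On this surface, $D^-$ restricts to a non-zero effective combination $C$ of the $C_j$, which is exceptional and has negative self-intersection. Then $(D\cdot C)>0$, a contradiction. By the claim, the matrix $-(E_i\cdot C_j)$ is invertible and its inverse has non-negative entries.

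On $Y=\pi^{-1}(X)$, write $\Delta_Y=\Delta'+\sum_ie_iE_i$ with the strict transform $\Delta'$ of $\Delta$. Then
\[
-\sum_ie_i(E_i\cdot C_j)=(K_{\bar Y}\cdot C_j)+(\Delta'\cdot C_j)\ge0.
\]
Thus all $e_i$ are non-negative. If $\Delta\in I$, then the right-hand side belongs to a fixed DCC set, and hence so do the $e_i$. For $\Delta_Y=\sum_Dc_DD$, we take $\fd=\prod_D\sO_Y(-rD)^{c_D/r}$.
\end{proof}

The deduction of the first three theorems from the fourth follows \cite{MN18} and \cite{K21}.

\begin{proof}[Proof of Theorems~\textup{\ref{thm:main}} to~\textup{\ref{thm:bounded}}]
Let $o\in X$ be a closed point and let $\Delta,\fa\in I$. Shrink $X$ about $o$ and take $\pi\colon Y\to X$ and $\fd$ as in Lemma~\ref{lem:model}. Every divisor $E$ over $X$ satisfies
\begin{equation}\label{eqn:final}
a_E(X,\Delta,\fa)=a_E(Y)-\ord_E\fd-\ord_E\fa.
\end{equation}
Extend $\fd$ and $\fa\sO_Y$ to $\bar Y$, in which $\pi^{-1}(o)$ is closed. Take a divisor which computes $\mld_o(X,\Delta,\fa)$, and apply Theorem~\ref{thm:substitute} to the product of the two $\bR$-ideals on a chart meeting its centre. The substitute $E$ has centre in $\pi^{-1}(o)$, so it also computes $\mld_o(X,\Delta,\fa)$. It satisfies $a_E(Y)\le l$ for some $l$ depending only on $\fX$ and $I$. For every pair $(X,\Gamma)$, we have $a_E(X,\Gamma)=a_E(Y,\Gamma_Y)\le l$ since $\Gamma_Y$ is effective. This proves Theorem~\ref{thm:bounded}.

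By (\ref{eqn:closed}), it suffices to prove Theorems~\ref{thm:main} and~\ref{thm:alc} for closed points. For the above $E$, the number $a_E(Y)$ belongs to a finite set, whilst $\ord_E\fd+\ord_E\fa$ belongs to a DCC set. Thus (\ref{eqn:final}) proves Theorem~\ref{thm:main}.

Suppose that the set in Theorem~\ref{thm:alc} contains a strictly increasing sequence of positive numbers $\tau_i$. Then $I\cup\bigcup_i\tau_iI$ is a DCC set. Applying the above argument to it, we obtain equalities
\[
a=a_{E_i}(Y_i)-(\ord_{E_i}\fd_i+\ord_{E_i}\fa_i)-\tau_i\ord_{E_i}\fb_i.
\]
Along a subsequence, $a_{E_i}(Y_i)$ is constant, and both the sum in brackets and $\ord_{E_i}\fb_i>0$ are non-decreasing. Then the right-hand side is strictly decreasing, which is absurd.

Finally, take an integer $l'>l/\min I$ and set $\fc=\prod_j(\fa_j+\fm^{l'})^{\sigma_j}$. Clearly $\mld_o(X,\Delta,\fa)\le\mld_o(X,\Delta,\fc)$. Let $E$ be the divisor in Theorem~\ref{thm:bounded}. If $\ord_E\fa_j\le l'$ for all $j$, then $a_E(X,\Delta,\fc)=a_E(X,\Delta,\fa)$. Otherwise $a_E(X,\Delta,\fc)\le l-l'\min I<0$. In both cases $\mld_o(X,\Delta,\fa)=\mld_o(X,\Delta,\fc)$, and Theorem~\ref{thm:adic} holds with $l'$.
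\end{proof}

\end{document}
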